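# A Subspace Framework for Semidefinite Programming in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider semidefinite programs with $m$ constraints on $n\times n$ matrices, where $m$ is much smaller than $n$. Huang, Jiang, Song, Tao and Zhang asked whether such programs can be solved to high accuracy in $mn^2+m^\omega+n^\omega$ operations. We answer this affirmatively for $m\le n^{0.16}$ and the current bounds on the matrix multiplication exponent $\omega$. The method resembles the interpolatory subspace framework of Aliyev, Benner, Mengi and Voigt. Each step is computed from small transfer functions that reproduce the Newton system of a barrier problem, so the large matrix is accessed only through products and preconditioned solves. We prove that accuracy $\varepsilon$ is reached with $O(\log(n/\varepsilon))$ Cholesky factorizations, however large $m\le n$ is.

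## 1. Introduction

The subject of this paper is the semidefinite program
$$
\text{minimize } c^Tx\quad\text{subject to}\quad S(x):=A_0+x_1A_1+\dots+x_mA_m\succeq0. \tag{1.1}
$$
Here the $A_i$ are real symmetric $n\times n$ matrices, $m\le n$, $n\ge2$ and $\|c\|=1$. We assume that $S(0)\succ0$, and that the feasible set $\mathcal K$ lies between two balls about the origin with known radii $r\le R$. Corollary 4.6 shows how programs in standard form are brought into this shape.

For $0<\varepsilon\le1$, an *$\varepsilon$-solution* is a pair $x\in\mathcal K$, $Z\succeq0$ with
$$
\operatorname{tr}(ZS(x))\le\varepsilon R,\qquad \big\|(\operatorname{tr}(A_iZ)-c_i)_{i=1}^m\big\|\le\varepsilon .
$$
Such a pair satisfies
$$
c^Tx'-\operatorname{tr}(ZS(x'))\ge c^Tx-3\varepsilon R\qquad\text{whenever }\|x'\|\le R. \tag{1.2}
$$
In particular, $x$ is optimal up to $3\varepsilon R$.

We put $L:=\log(nR/(r\varepsilon))$ and let $\widetilde O$ hide powers of $\log(nL)$. Norms are Euclidean or spectral unless marked otherwise, and $\|h\|_H^2:=h^THh$. We count exact arithmetic operations, including square roots and Gaussian samples. The number $\omega>2$ is any exponent for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. By [16], every $\omega>9/4$ qualifies.

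Up to subpolynomial factors and powers of $L$, cutting plane methods solve (1.1) in $m(mn^2+m^2+n^\omega)$ operations [9, 12]. The interior point method of [8] needs $\sqrt n\,(mn^2+m^\omega+n^\omega)$. Huang et al. [7] asked whether $mn^2+m^\omega+n^\omega$ operations suffice, and confirmed this for $m=\Omega(n^2)$. For linear programs with few variables, nearly linear time is known [4].

The closest earlier work is that of Song and Zhang [17]. They extend the Lee–Sidford barrier [11] to semidefinite programs, which lowers the iteration count to $\widetilde O(\sqrt m)$ per digit of accuracy and yields a faster solver. We claim neither this iteration count nor the existence of such a barrier as new, and we do not compare with their operation count term by term. Factorizing $S(x)$ in each of these iterations would cost $\sqrt m\,n^\omega$. To our knowledge, no earlier bound for general programs has the term $n^\omega$ without a polynomial factor in front of it.

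We remove this factor. For $m\le n^{0.16}$, an $\varepsilon$-solution is found in
$$
\widetilde O\big((n^\omega+m^{3/2}n^{2+o(1)})\,L\big) \tag{1.3}
$$
operations. For $\omega\ge9/4$ the first term dominates, which answers the question of [7] in this range. No polynomially faster method is known even for $m=1$, where (1.1) asks for an extreme eigenvalue of a definite pencil. At $m=n^{0.16}$ and $\omega\approx 9/4$, cutting planes cost about $n^{2.41}$, and one factorization in each of $\sqrt m$ iterations costs $n^{2.33}$. The bound (1.3) is about $n^{2.25}$.

Our method resembles the framework of Aliyev, Benner, Mengi and Voigt [1] for $\mathcal H_\infty$-norm minimization. They restrict a large parameter-dependent pencil to small subspaces built from linear solves. The reduced transfer function is then a Hermite interpolant of the full one, and it determines the next iterate. Convergence follows from the interpolation and from uniform bounds on third derivatives.

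In contrast, a barrier for (1.1) involves all $n$ dimensions, not a transfer function with few inputs. We show that its Newton system is nevertheless reproduced, to sufficient accuracy, by two transfer functions with $\widetilde O(m)$ inputs. A step then requires only products and linear solves. One factorization preconditions all of these solves while the duality gap shrinks by a constant factor. Reusing factorizations is an old idea in interior point methods [10], and our choice of inputs follows the trace estimator Hutch++ [14].

**Outline.** Section 2 defines the reduced problems and gives their interpolation properties. Section 3 proves linear convergence and bounds the variation of $S(x)$ between iterates. Section 4 describes the complete method and proves (1.3). The derivative bounds are proved in the appendix.

## 2. Subspace Framework

Let $q$ be the smallest odd integer with $2^q\ge16n$, and let $p:=2q$. A *state* is a pair $z=(x,G)$ with $S(x)\succ0$ and $G\in\mathbb R^{m\times m}$ invertible. Choose $F$ with $F^TS(x)F=I$, and define
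$$
B(h):=F^T\Big(\sum_i(Gh)_iA_i\Big)F,\qquad B_j:=B(e_j),\qquad \Phi(K):=\sum_jB_jKB_j,\qquad Y:=\Phi(I).
$$
Thus $F^TS(x+Gh)F=I+B(h)$. By the Cauchy–Schwarz inequality,
$$
\|B(h)\|^2\le\|Y\|\,\|h\|^2. \tag{2.1}
$$
For a cost vector $d\in\mathbb R^m$ we minimize
$$
f_d(z):=d^Tx+\tfrac1q\operatorname{tr}Y^q-\log\det(GG^T).
$$
The last term rewards a large ellipsoid about $x$, and by (2.1) the middle term keeps a fixed fraction of it feasible. Minimization over $G$ is a matrix form of the program that defines Lewis weights [5, 11]; compare [17]. We keep $G$ as a variable and prove every estimate that we need.

Put $W:=Y^{q-1}$ and $\Omega:=Y^q+\Phi(W)$. The Newton system is built from
$$
\Gamma_{ij}:=\operatorname{tr}(WB_iB_j),\qquad g_j:=\operatorname{tr}(\Omega B_j),\qquad H_{ij}:=\operatorname{tr}(\Omega B_iB_j).
$$
These quantities and $f_d$ do not depend on the choice of $F$. The matrices $\Gamma$ and $H$ are symmetric positive semidefinite, and $\operatorname{tr}\Omega=2\operatorname{tr}Y^q=2\operatorname{tr}\Gamma$. We write $\Theta:=(\Gamma,g,H,\operatorname{tr}\Omega)$ and measure such tuples by the Euclidean norm of all their entries.

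Forming $\Theta$ from its definition takes $m$ matrix products of order $n$. We use reduced transfer functions instead. For a matrix $U$ with $n$ rows, let the columns of $V$ be an orthonormal basis of the column space of $[U,B_1U,\dots,B_mU]$. Define
$$
\mathcal H_U(h):=U^T(I+B(h))^{-1}U,\qquad \mathcal H_U^V(h):=U^TV\big(I+V^TB(h)V\big)^{-1}V^TU .
$$
With $b:=F^{-T}U$, the first function equals $b^TS(x+Gh)^{-1}b$. The columns of $FV$ span the same space as those of $S(x)^{-1}b$ and $S(x)^{-1}A_iS(x)^{-1}b$, $i=1,\dots,m$. The next lemma is therefore a symmetric instance of the interpolation property used in [1, 2].

**Lemma 2.1 (Hermite interpolation).** *The functions $\mathcal H_U$ and $\mathcal H_U^V$ agree to second order at $h=0$, and*
$$
\operatorname{tr}\mathcal H_U^V(h)=\|U\|_F^2-\sum_jh_j\operatorname{tr}(U^TB_jU)+\sum_{i,j}h_ih_j\operatorname{tr}(U^TB_iB_jU)+O(\|h\|^3). \tag{2.2}
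$$

*Proof.* Expand both inverses in Neumann series, and use $VV^TU=U$ and $VV^TB(h)U=B(h)U$. ∎

If $UU^T$ were equal to $W$ or $\Omega$, the coefficients in (2.2) would give $\Theta$. Algorithm 1 finds a narrow $U$ for which this is nearly true. It captures the dominant directions and samples the rest. We fix the constants
$$
\varrho:=\frac1{400p^3},\quad \zeta:=\frac{\varrho}{14p},\quad \lambda_0:=\frac{\zeta}{12p},\quad \eta:=\frac{\lambda_0}{24p},\quad s:=\frac1{128p},\quad k:=\Big\lceil\frac{4\cdot10^5\,m}{\eta}\Big\rceil .
$$
In particular, $k=\widetilde O(m)$.

> **Algorithm 1. Choice of the inputs, $U=\operatorname{compress}(N)$ for $N\in\mathbb R^{n\times\nu}$.**
> 1. Draw standard Gaussian matrices $\Xi_1\in\mathbb R^{n\times(2k+1)}$ and $\Xi_2\in\mathbb R^{\nu\times k}$.
> 2. Compute an orthonormal basis $Q$ of the column space of $N^T\Xi_1$.
> 3. Return $U=[\,NQ,\;k^{-1/2}N(I-QQ^T)\Xi_2\,]$.

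> **Algorithm 2. One step of the subspace framework at $z=(x,G)$ for the cost $d$.**
> 1. $U_1\leftarrow\operatorname{compress}(W^{1/2})$, where $W^{1/2}=Y^{(q-1)/2}$.
> 2. $U_2\leftarrow\operatorname{compress}([W^{1/2}B_1,\dots,W^{1/2}B_m,\;B_1U_1,\dots,B_mU_1])$.
> 3. Read off from (2.2) the coefficients $\widehat\Gamma_{ij}=\operatorname{tr}(U_1^TB_iB_jU_1)$, $\widehat g_j=\operatorname{tr}(U_2^TB_jU_2)$ and $\widehat H_{ij}=\operatorname{tr}(U_2^TB_iB_jU_2)$. Put $\widehat\Theta=(\widehat\Gamma,\widehat g,\widehat H,\|U_2\|_F^2)$.
> 4. Run lines 1–3 independently $O(\log(nL))$ times. Keep a run whose $\widehat\Theta$ is within $\eta/24$ of those of more than half of the runs.
> 5. $h\leftarrow-s\widehat H^{-1}(G^Td-\widehat g)$ and $X\leftarrow-s(\widehat\Gamma-I)$.
> 6. Return $(x+Gh,\;G(I+X/2))$.

The vector $h$ is a damped Newton step for the reduced problem of minimizing $d^TGh+\operatorname{tr}\mathcal H_{U_2}^V(h)$.

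**Lemma 2.2.** *Let $U=\operatorname{compress}(N)$, and let the matrices $K_\alpha$ satisfy $\sum_\alpha K_\alpha K_\alpha^T\preceq\beta I$. Then $\mathbb E\,UU^T=NN^T$, and*
$$
\mathbb E\,\Big\|\big(\operatorname{tr}((UU^T-NN^T)K_\alpha)\big)_\alpha\Big\|\le 9\sqrt\beta\,\|N\|_F^2/k .
$$

*Proof.* Let $N':=N(I-QQ^T)$, and let $\sigma_j$ be the singular values of $N$. Theorem 10.6 of [6], with target rank $k$ and oversampling $k+1$, states that
$$
\mathbb E\|N'\|\le2\sigma_{k+1}+\frac{e\sqrt{2k+1}}{k+1}\Big(\sum_{j>k}\sigma_j^2\Big)^{1/2}.
$$
Hence $\mathbb E\|N'\|\le6\|N\|_F/\sqrt k$. If $2k+1>\min(n,\nu)$, then $N'=0$ almost surely, so this bound still holds.

Given $Q$, the matrix $UU^T$ has mean $NN^T$. Moreover, $\operatorname{tr}(UU^TK)$ has variance at most
$$
\tfrac2k\|N'^TKN'\|_F^2\le\tfrac2k\|N'\|^2\operatorname{tr}(NN^TKK^T).
$$
Summing over $K=K_\alpha$ bounds the conditional mean of the error by $\sqrt{2\beta/k}\,\|N\|_F\|N'\|$. It remains to average over $Q$. ∎

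**Proposition 2.3 (Accuracy of the reduced data).** *Let $B_1,\dots,B_m$ be any symmetric matrices with $\|Y\|\le3$ and $\operatorname{tr}Y^q\le2m$. The run kept in line 4 satisfies $\|\widehat\Theta-\Theta\|\le\eta/16$, except with probability $(nL)^{-C}$. Here $C$ is any prescribed constant.*

*Proof.* We have $\operatorname{tr}\Omega\le4m$ and $\operatorname{tr}W\le2\operatorname{tr}Y^q+2^{1-q}n\le5m$. Let $K$ range over the matrices $I$, $B_j$ and $B_iB_j$. Then
$$
\sum_KKK^T=I+Y+\Phi(Y)\preceq13I .
$$
Write $\Phi(K)=M^T(I\otimes K)M$, where $M$ stacks the $B_j$ vertically. This gives $\Phi(K)\Phi(K)^T\preceq\|Y\|\Phi(KK^T)$, and therefore $\sum_K\Phi(K)\Phi(K)^T\preceq117I$.

The matrix $N$ compressed in line 2 satisfies $NN^T=\Omega_1:=Y^q+\Phi(U_1U_1^T)$, and $\mathbb E\operatorname{tr}\Omega_1=\operatorname{tr}\Omega$. Also,
$$
\operatorname{tr}((U_2U_2^T-\Omega)K)=\operatorname{tr}((U_2U_2^T-\Omega_1)K)+\operatorname{tr}((U_1U_1^T-W)\Phi(K)).
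$$
Apply Lemma 2.2 to these two terms and to $\widehat\Gamma-\Gamma$. For a single run we obtain
$$
\mathbb E\|\widehat\Theta-\Theta\|\le9\big(4\sqrt{13}+5\sqrt{117}+5\sqrt{13}\big)\frac mk\le\frac{\eta}{500}.
$$
So each run is within $\eta/48$ of $\Theta$ with probability at least $9/10$. By Hoeffding's inequality, more than half of the runs are, except with the stated probability. Each of these runs passes the test in line 4. Any run that passes is within $\eta/24$ of one of them. ∎

**Remark 2.4.**

**(i)** Only the blocks $B_jU$ that generate the subspace are computed. Neither $V$ nor $V^TB_jV$ has to be formed.

**(ii)** Unlike in [1], the subspaces are not accumulated. Information from earlier iterates is carried by $G$.

## 3. Rate of Convergence Analysis

We use local coordinates $\xi=(h,X)$, with $h\in\mathbb R^m$ and $X$ symmetric, and set
$$
z\oplus\xi:=(x+Gh,\;Ge^{X/2}).
$$
Every state has this form up to an orthogonal right factor of $G$, which does not affect $f_d$. Put $v:=(G^Td-g,\;\Gamma-I)$. Our first lemma bounds the third derivative by the second, as in generalized self-concordance [3]. It is proved in the appendix.

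**Lemma 3.1 (Uniform derivative bounds).** *For any state $z$ and any $\xi=(h,X)$, let $\varphi(\tau):=f_d(z\oplus\tau\xi)$, $a:=\operatorname{tr}(\Gamma X^2)$, $b:=h^THh$ and $\kappa:=\max(\|X\|,\|B(h)\|)$.*

**(i)** *The function $\varphi$ is convex, and $\varphi'(0)=\langle v,\xi\rangle$.*

**(ii)** *We have $\max(b,\,a/(2p))\le\varphi''(0)\le2pa+(2p+1)b$.*

**(iii)** *If $\kappa\le1/(100p^3)$, then $\frac34\varphi''(0)\le\varphi''(\tau)\le\frac43\varphi''(0)$ for $\tau\in[0,1]$.*

A state is *balanced* if $\frac12I\preceq\Gamma\preceq\frac32I$. At such a state we use the norm given by $\|\xi\|_z^2:=h^THh+\|X\|_F^2$. Its dual norm is $\|\cdot\|_z^*$, and we put $\lambda_d(z):=\|v\|_z^*$.

**Lemma 3.2.** *At a balanced state the following hold.*

**(i)** *$\operatorname{tr}\Omega\le3m$, $\|Y\|\le2$ and $H\succeq I/8$.*

**(ii)** *$\|B(h)\|\le4\|h\|_H$ and $\|g\|_{H^{-1}}\le\sqrt{3m}$.*

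**(iii)** *For $\|\xi\|_z\le\varrho$,*
$$
\frac{\|\xi\|_z^2}{14p}\le f_d(z\oplus\xi)-f_d(z)-\langle v,\xi\rangle\le2p\|\xi\|_z^2. \tag{3.1}
$$

*Proof.* **(i)** We have $\|Y\|^q\le\operatorname{tr}Y^q=\operatorname{tr}\Gamma\le3m/2\le2^q$, which gives the first two claims. For $y\ge0$ we have $y^q\ge y^{q-1}/2-2^{-q}$. With $B=B(h)$ and (2.1), it follows that
$$
h^THh\ge\operatorname{tr}(Y^qB^2)\ge\tfrac12h^T\Gamma h-2^{-q}\operatorname{tr}B^2\ge\big(\tfrac14-\tfrac18\big)\|h\|^2 .
$$

**(ii)** The first bound follows from (2.1) and (i). For the second, $(g^Th)^2=(\operatorname{tr}\Omega B)^2\le\operatorname{tr}\Omega\cdot h^THh$.

**(iii)** Here $\kappa\le4\varrho=1/(100p^3)$. Lemma 3.1(ii) gives $\|\xi\|_z^2/(5p)\le\varphi''(0)\le3p\|\xi\|_z^2$. Now use Lemma 3.1(iii) and Taylor's formula. ∎

Let $\Delta_d(z):=f_d(z)-\inf f_d$. We call $z$ *centered* for $d$ if $\Delta_d(z)\le\zeta^2/(8p)$. We call it *tight* for $d$ if it is balanced and $\lambda_d(z)\le\lambda_0$.

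**Lemma 3.3 (Proximity).**

**(i)** *If $z$ is balanced and $\lambda_d(z)\le\zeta$, then $\Delta_d(z)\le4p\lambda_d(z)^2$. In particular, tight states are centered.*

**(ii)** *If $z$ is centered, then it is balanced and $\lambda_d(z)^2\le8p\Delta_d(z)\le\zeta^2$.*

*Proof.* Write $\lambda=\lambda_d(z)$.

**(i)** For $\|\xi\|_z\le\varrho$, (3.1) gives
$$
f_d(z\oplus\xi)-f_d(z)\ge-\lambda\|\xi\|_z+\frac{\|\xi\|_z^2}{14p}\ge-4p\lambda^2 .
$$
The middle expression is nonnegative at $\|\xi\|_z=\varrho$. By convexity along rays, $f_d(z\oplus\xi)\ge f_d(z)$ for all larger $\xi$.

**(ii)** Suppose that $\Gamma$ has an eigenvalue $\gamma$ with $|\gamma-1|>1/2$ and unit eigenvector $u$. Then $\gamma\le3|\gamma-1|$. Take $h=0$ and $X=-\varrho\operatorname{sign}(\gamma-1)uu^T$. By Lemma 3.1, $f_d$ decreases by at least
$$
\varrho|\gamma-1|-\tfrac43p\gamma\varrho^2\ge\varrho/4 .
$$
This exceeds $\Delta_d(z)$, a contradiction. So $z$ is balanced.

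By (3.1), a steepest descent step of length $\min(\lambda/(4p),\varrho)$ decreases $f_d$ by at least $\min(\lambda^2/(8p),\,2p\varrho^2)$. Since $\Delta_d(z)<2p\varrho^2$, the claim follows. ∎

We call a step of Algorithm 2 *accurate* if $\|\widehat\Theta-\Theta\|\le\eta/8$.

**Theorem 3.4 (Linear convergence).** *Let $\Delta_*:=36p\eta^2=\lambda_0^2/(16p)$.*

**(i)** *An accurate step maps a centered state $z$ to a centered state $z^+$ with*
$$
\Delta_d(z^+)-\Delta_*\le\Big(1-\frac1{4096p^2}\Big)\big(\Delta_d(z)-\Delta_*\big).
$$

**(ii)** *Let $z$ be tight for $d$, and let $\|G^T(d'-d)\|_{H^{-1}}\le\lambda_0$. Then $z$ is centered for $d'$, and $j_*:=\lceil4096p^2\log(256p^2)\rceil$ accurate steps give a state that is tight for $d'$.*

**(iii)** *The condition on $d'$ in (ii) holds if $d'=(1\pm\alpha)d$ with $\alpha:=\lambda_0/(2\sqrt m)$. It also holds if $\|d\|,\|d'\|\le\lambda_0/(4D)$, where $D\ge\operatorname{diam}\mathcal K$.*

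*Proof.* **(i)** Let $\mathcal N:=\operatorname{diag}(H,I)$ and $\widehat{\mathcal N}:=\operatorname{diag}(\widehat H,I)$, and write $\lambda=\lambda_d(z)\le\zeta$. Since $H\succeq I/8$, we have $\frac12\mathcal N\preceq\widehat{\mathcal N}\preceq2\mathcal N$. For the same reason, $(G^Td-\widehat g,\,\widehat\Gamma-I)$ is within $\eta/2$ of $v$ in the dual norm.

The new state is $z\oplus\xi$ with $\xi=(h,X')$ and $X':=2\log(I+X/2)$. Here
$$
\|X'-X\|_F\le\|X\|_F^2/2\le2s^2\zeta^2\le s\eta/2 .
$$
Thus $\xi=-s\widehat{\mathcal N}^{-1}(v+w)$ for some $w$ with $\|w\|_z^*\le\eta$. It follows that
$$
\|\xi\|_z\le2s(\lambda+\eta)\le\varrho,\qquad \langle v,\xi\rangle\le-s\lambda^2/4+s\eta^2 .
$$
By (3.1) and $16ps^2=s/8$,
$$
f_d(z^+)-f_d(z)\le-s\lambda^2/8+9s\eta^2/8 .
$$
Inserting $\lambda^2\ge\Delta_d(z)/(4p)$ from Lemma 3.3(i) gives the inequality. The state $z^+$ is centered because $\Delta_*\le\zeta^2/(8p)$.

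**(ii)** We have $\lambda_{d'}(z)\le2\lambda_0$, so $\Delta_{d'}(z)\le16p\lambda_0^2\le\zeta^2/(8p)$. After $j_*$ steps, $\Delta_{d'}\le2\Delta_*=\lambda_0^2/(8p)$. Lemma 3.3(ii) then gives tightness.

**(iii)** In the first case, use $\|G^Td\|_{H^{-1}}\le\lambda_0+\sqrt{3m}\le2\sqrt m$. In the second case, (2.1) shows that $x\pm Gh/\sqrt2\in\mathcal K$ for $\|h\|\le1$. Hence $\|G\|\le D/\sqrt2$, and the claim follows from $H\succeq I/8$. ∎

The next result allows a factorization to be reused. Analogous inclusions for self-concordant barriers are classical [15].

**Proposition 3.5 (Variation of the slack matrix).** *Let $z=(x,G)$ be centered for $d$.*

**(i)** *If $x'=x+Gh\in\mathcal K$ and $u:=d^T(x'-x)$, then $u\ge-4m$ and $\|h\|_H\le30m+8\max(u,0)$.*

**(ii)** *If $(x',G')$ is centered for $\beta d$, where $1/\theta\le\beta\le\theta$, then*
$$
(250\theta m)^{-1}S(x)\preceq S(x')\preceq250\theta m\,S(x).
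$$

*Proof.* **(i)** Put $\sigma:=\|h\|_H$ and $B:=B(h)$. Then $-I\preceq B\preceq4\sigma I$, and hence $B^2\preceq I+4\sigma(B+I)$. We also have $|\operatorname{tr}(\Omega B)-u|\le\zeta\sigma$. Taking the trace against $\Omega$ gives
$$
\sigma^2\le3m+4\sigma(u+\zeta\sigma+3m).
$$
Since $4\zeta\le1/2$, either $\sigma\le1$ or $\sigma\le30m+8\max(u,0)$.

Furthermore, $u\ge\operatorname{tr}(\Omega B)-\zeta\sigma\ge-3m-\zeta\sigma$. If $u<0$, then $\sigma\le30m$, and therefore $u\ge-4m$.

**(ii)** Part (i), applied at $x'$, gives $\beta d^T(x-x')\ge-4m$. Hence $u\le4\theta m$ and $\sigma\le62\theta m$. It follows that $S(x')\preceq(1+4\sigma)S(x)\preceq250\theta m\,S(x)$. The other inequality follows by symmetry. ∎

## 4. Computational Cost

### 4.1. Implementation Details

To obtain an explicit starting state, we add a variable $\rho$. With $R':=4\sqrt mR$, define
$$
\ell_0:=R'-\rho,\qquad \ell_i:=\rho+x_i\quad(1\le i\le m),\qquad \ell_{m+1}:=\rho-\sum_ix_i .
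$$
In this subsection, the results and constants of Sections 2 and 3 refer to the matrix
$$
\bar S(x,\rho):=\operatorname{diag}(S(x),\ell_0,\dots,\ell_{m+1}).
$$
It has order $\bar n=n+m+2$ and $\bar m=m+1$ variables.

Its feasible set $\bar{\mathcal K}$ lies in $\mathcal K\times[0,R']$, so its diameter is at most $D:=6\sqrt mR$. The set contains the ball of radius $r$ about $(0,R'/2)$. For $x\in\mathcal K$ and $\rho=R'/2$, all $\ell_i$ are at least $R'/4$.

**Lemma 4.1 (Starting state).** *Let $\mathcal L$ be the matrix of the linear map $(x,\rho)\mapsto(\ell_1,\dots,\ell_{m+1})$, and let $\rho_0:=r\lambda_0/\bar n$. The state with $(x,\rho)=(0,\rho_0)$ and $G=\rho_0\mathcal L^{-1}$ is tight for $d_0:=(0,\,2\bar m/\rho_0)$.*

*Proof.* Choose $F$ block diagonal. Then $B_j=\operatorname{diag}(B_j',e_je_j^T)$, where $B_j'$ comes from $S$ and $\ell_0$. The vector $\mathcal L^{-1}e_j$ has $\rho$-component $1/\bar m$, and its $x$-component has norm at most $1$. Since $\mathcal K$ contains the ball of radius $r$, we get $\|B_j'\|\le\rho_0/r$. So $Y':=\sum_j(B_j')^2$ has norm at most $\lambda_0^2/\bar n$, and $\operatorname{tr}Y'^q\le\lambda_0^4$.

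The blocks $e_je_j^T$ contribute $I$ to $\Gamma$, and they contribute $(2,\dots,2)^T=G^Td_0$ to $g$. The blocks $B_j'$ add to $\Gamma$ a semidefinite matrix of trace at most $\lambda_0^4$. As in Lemma 3.2(ii), they add to $g$ a vector of squared $H^{-1}$-norm at most $2\lambda_0^4$. Hence the state is balanced and $\lambda_{d_0}\le\lambda_0$. ∎

The complete method depends on a parameter $\theta\in[2,n]$.

> **Algorithm 3. The complete method.** Start from the state of Lemma 4.1 with $d=d_0$. After every change of $d$, take $j_*$ steps of Algorithm 2.
> 1. Multiply $d$ by $1-\alpha$ until $\|d\|\le\lambda_0/(4D)$.
> 2. Set $d=t(c,0)$ with $t=\lambda_0/(4D)$. Multiply $t$ by $1+\alpha$ until $t\ge32\bar m/(\varepsilon R)$.
> 3. Return $x$ and the matrix $Z$ of Lemma 4.3.
>
> Compute a Cholesky factorization $\bar S=\Lambda\Lambda^T$ at the first step of stages 1 and 2. Recompute it whenever $\|d\|$ has changed by a factor greater than $\theta$ since the last factorization.

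Between factorizations, the stored $\Lambda$ yields a sufficiently good substitute for $F$.

**Lemma 4.2 (Reuse of the factorization).** *Suppose that all earlier steps were accurate, and let $T:=\Lambda^{-1}\bar S\Lambda^{-T}$ at the current state. There is an explicit polynomial $\pi$ of degree $\widetilde O(\theta m)$ such that Algorithm 2, run with $\widetilde F:=\Lambda^{-T}\pi(T)$ in place of $F$, is accurate except with probability $(nL)^{-C}$.*

*Proof.* By Theorem 3.4 and Proposition 3.5(ii), the spectrum of $T$ lies in $[1/\chi,\chi]$, where $\chi:=250\theta\bar m$. The function $y^{-1/2}$ is analytic and of size $O(\sqrt\chi)$ in a Bernstein ellipse for this interval with parameter $1+1/\chi$. By [18, Theorem 8.2], its Chebyshev interpolant $\pi$ of degree $O(\chi\log(\chi/\varepsilon_1))$ satisfies $|\pi(y)\sqrt y-1|\le\varepsilon_1$ on the interval.

The matrix $F:=\Lambda^{-T}T^{-1/2}$ satisfies $F^T\bar SF=I$. Moreover, $\widetilde F=F(I+E)$ with $E$ symmetric and $\|E\|\le\varepsilon_1$. So the algorithm works with the matrices
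$$
\widetilde B_j=(I+E)B_j(I+E),\qquad \|\widetilde B_j-B_j\|\le5\varepsilon_1 .
$$
For small $\varepsilon_1$ we have $\|\widetilde Y-Y\|=O(m\varepsilon_1)$ and $\|\widetilde Y\|\le3$. Hence $\|\widetilde Y^j-Y^j\|=O(q3^qm\varepsilon_1)$ for $j\le q$.

Since $3^q=n^{O(1)}$, it follows that $\|\widetilde\Theta-\Theta\|\le n^{O(1)}\varepsilon_1$. A suitable $\varepsilon_1=n^{-O(1)}$ makes this at most $\eta/16$ and ensures $\operatorname{tr}\widetilde Y^q\le2\bar m$. Now apply Proposition 2.3 to the $\widetilde B_j$. ∎

**Lemma 4.3 (Dual solution).** *Suppose that the final state is tight for $d=t(c,0)$. Factorize $\bar S$ once more to obtain an exact $F$, and let $U=U_2$ come from an accurate run of lines 1–4 of Algorithm 2. Then $O(L)$ products of $B_1,\dots,B_{\bar m}$ with blocks of $O(k)$ columns give a matrix $Z$ of rank $O(k)$, in factored form, such that $(x,Z)$ is an $\varepsilon$-solution.*

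*Proof.* Put $U(h):=(I+B(h)/2)U$ and $w_j(h):=\operatorname{tr}(U^TB(h)B_jB(h)U)$. Then
$$
\operatorname{tr}(U(h)^TB_jU(h))=\widehat g_j+(\widehat Hh)_j+w_j(h)/4 .
$$
We want these numbers to equal $(G^Td)_j$. To this end, iterate
$$
\Psi(h):=\widehat H^{-1}\big(G^Td-\widehat g-w(h)/4\big)
$$
from $h=0$. In the $\widehat H$-norm we have $\|\Psi(0)\|\le2\lambda_0$. For every vector $y$,
$$
|y^T(w(h)-w(h'))|=|\operatorname{tr}(U^TB(h+h')B(y)B(h-h')U)|\le5\|y\|_{\widehat H}\|h+h'\|_{\widehat H}\|h-h'\|_{\widehat H}.
$$
So $\Psi$ maps the $\widehat H$-ball of radius $4\lambda_0$ into itself, with Lipschitz constant $10\lambda_0\le1/2$. After $j$ iterations, the residual $\widehat H(\Psi(h)-h)$ has $\widehat H^{-1}$-norm at most $2^{-j}$.

Let $\bar Z:=t^{-1}FU(h)U(h)^TF^T$. At the final point,
$$
\operatorname{tr}(\bar Z\bar S)=\|U(h)\|_F^2/t\le16\bar m/t\le\varepsilon R/2 .
$$
Let $\bar e$ be the gradient of the affine function $\operatorname{tr}(\bar Z\bar S(x,\rho))-c^Tx$. Then $-tG^T\bar e$ is the residual above. By Proposition 3.5(i), on all of $\bar{\mathcal K}$ this function stays within $2^{1-j}(30\bar m/t+8D)$ of its value at the final point. Since $\bar{\mathcal K}$ contains a ball of radius $r$, $j=O(L)$ iterations give $\|\bar e\|\le\varepsilon/(10\sqrt m)$.

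Let $Z$ be the leading $n\times n$ block of $\bar Z$, and let $z_0,\dots,z_{m+1}\ge0$ be the remaining diagonal entries. Then $\operatorname{tr}(ZS(x))\le\varepsilon R/2$. Moving $\rho$ to $R'/2$ changes $\operatorname{tr}(\bar Z\bar S)$ by at most $\|\bar e\|R'$. Therefore
$$
\frac{R'}4\sum_iz_i\le\frac{\varepsilon R}2+\|\bar e\|R' .
$$
Finally, $\operatorname{tr}(A_iZ)-c_i=\bar e_i-z_i+z_{m+1}$ for $1\le i\le m$. This vector has norm at most
$$
\|\bar e\|+\sqrt m\sum_iz_i\le5\sqrt m\|\bar e\|+\varepsilon/2\le\varepsilon .\qquad∎
$$

### 4.2. Main Results

**Theorem 4.4.** *For $m\le n$ and $2\le\theta\le n$, Algorithm 3 returns an $\varepsilon$-solution of (1.1) with probability at least $1-1/n$. It uses*
$$
O(1+L/\log\theta)
$$
*Cholesky factorizations of matrices $S(x)$, and $\widetilde O(\sqrt m\,L)$ steps. Each step requires*

* *forming $S(x)$ once;*
* *$\widetilde O(1)$ products of each $A_i$ with a block of $\widetilde O(m)$ columns;*
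* *$\widetilde O(\theta m)$ products of $S(x)$, $\Lambda^{-1}$ and $\Lambda^{-T}$ with blocks of $\widetilde O(m^2)$ columns;*
* *$\widetilde O(\theta m^3n)$ further operations.*

*Proof.* In each of stages 1 and 2, $\|d\|$ changes monotonically by a total factor $e^{O(L)}$. So there are $O(1+L/\log\theta)$ factorizations and $O(j_*L/\alpha)=\widetilde O(\sqrt m\,L)$ steps. Factorizing $\bar S$ amounts to factorizing $S(x)$.

By Lemma 4.2 and a union bound, all steps are accurate with the stated probability. Lemma 4.1 and Theorem 3.4 then show that the final state is tight. Lemma 4.3 gives the output, at a cost no greater than that of $O(L)$ steps.

Apart from operations on small blocks, Algorithm 2 consists of $\widetilde O(1)$ applications of the two maps
$$
P\mapsto(B_1P,\dots,B_{\bar m}P),\qquad (P_1,\dots,P_{\bar m})\mapsto\sum_jB_jP_j
$$
to blocks of $O(k)$ columns. Indeed, multiplication by $Y$ is their composition, and $W^{1/2}$ is an integer power of $Y$.

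Each map multiplies every $A_i$ by one block, forms $\bar m$ linear combinations with coefficients from $G$, and applies $\widetilde F$ and $\widetilde F^T$ to $O(mk)$ columns. Lemma 4.2 and the Chebyshev recurrence give the stated number of products for the last task.

The remaining work consists of these linear combinations, the vector operations of the recurrence, the products with the stored blocks $B_jU_1$, the orthonormalization of matrices of size $\widetilde O(mn)\times O(k)$, the computation of $\widehat\Theta$ and $\pi$, and operations on matrices of order $\bar m$. Together these cost $\widetilde O(\theta m^3n)$. ∎

**Corollary 4.5 (Matrix multiplication time).** *If $m=O(n^{0.16})$, an $\varepsilon$-solution is found in $\widetilde O((n^\omega+m^{3/2}n^{2+o(1)})L)$ operations with probability at least $1-1/n$. If in addition $\omega\ge9/4$ and $R/(r\varepsilon)\le n^{O(1)}$, then $O(1)$ factorizations and $O(n^\omega)$ operations suffice.*

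*Proof.* A Cholesky factor and its inverse cost $O(n^\omega)$. By [19], an $n\times n$ matrix can be multiplied by an $n\times n^{0.321}$ matrix in $n^{2+o(1)}$ operations. All blocks in Theorem 4.4 have $\widetilde O(n^{0.32})$ columns, so a step costs $\widetilde O(\theta mn^{2+o(1)})$.

The first claim follows with $\theta=2$. For the second, take $\theta=\max(2,n^{0.005})$. All steps together then cost $n^{2.245+o(1)}$. ∎

The next corollary concerns the standard form considered in [7, 8], after scaling. No strictly feasible point is assumed.

**Corollary 4.6 (Standard form).** *Let $C,A_1,\dots,A_m$ be symmetric with norm at most $1$, and let $m=O(n^{0.16})$. Suppose that*
$$
\mathrm{OPT}:=\max\{\operatorname{tr}(CZ):\ \operatorname{tr}(A_iZ)=b_i\ (1\le i\le m),\ Z\succeq0\}
$$
*is attained at a matrix of trace at most $1$. Within the cost and probability of Corollary 4.5, with $L=O(\log(n/\varepsilon))$, one finds $Z\succeq0$ such that*
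$$
\operatorname{tr}(CZ)\ge\mathrm{OPT}-\varepsilon,\qquad\sum_i|\operatorname{tr}(A_iZ)-b_i|\le\varepsilon .
$$

*Proof.* Minimize $y_0+b^Ty$ over the box $[0,4]\times[-3/\varepsilon,3/\varepsilon]^m$, subject to $y_0I+\sum_iy_iA_i-C\succeq0$. The box adds $2m+2$ diagonal entries to the matrix inequality. About the point $(2,0)$ we may take $r=(m+1)^{-1/2}$ and $R=2+3\sqrt m/\varepsilon$. The whole box lies in the ball of radius $R$. By weak duality, every feasible value is at least $\mathrm{OPT}$.

Normalize the objective and solve to accuracy $\varepsilon/(3R\sqrt{m+1})$. Let $Z$ be the leading block of the dual matrix, with the normalization undone. Apply (1.2) to the points of the box, drop the nonnegative terms that come from the box constraints, and minimize over the box. This gives
$$
\operatorname{tr}(CZ)-\frac3\varepsilon\sum_i|\operatorname{tr}(A_iZ)-b_i|-4\max(\operatorname{tr}Z-1,0)\ge\mathrm{OPT}-\varepsilon\ge-2 .
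$$
Both claims follow, since $\operatorname{tr}(CZ)\le1+\max(\operatorname{tr}Z-1,0)$. ∎

**Remark 4.7.** Theorem 4.4 also applies with sparse factorizations. Suppose that the union of the sparsity patterns of the $A_i$ is planar. Nested dissection then costs $O(n^{3/2})$ and gives a factor with $O(n\log n)$ nonzero entries [13]. The total cost is $O(n^{3/2}L)+\widetilde O(m^{7/2}nL)$.

## 5. Concluding Remarks

We have shown that the number of large factorizations needed to solve a semidefinite program need not grow with the number of constraints. With the current bounds on $\omega$, this gives matrix multiplication time for $m\le n^{0.16}$.

Our answer to the question of [7] is limited to this range. If $\omega$ turns out to be $2$, the bound (1.3) exceeds the input size by a factor of about $\sqrt m$. We have not analyzed rounding errors or run numerical experiments, and the constants are chosen for the proofs rather than for practical use.

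## Appendix A. Proof of Lemma 3.1

Write $B=B(h)$, and let $M\in\mathbb R^{mn\times n}$ stack the $B_j$, so that $M^TM=Y$. At the state $z\oplus\tau\xi$ we may replace $F$ by $F(I+\tau B)^{-1/2}$. The matrix $M$ then becomes
$$
\big(e^{\tau X/2}\otimes(I+\tau B)^{-1/2}\big)\,M\,(I+\tau B)^{-1/2}.
$$
Define
$$
\mathbf M:=\begin{bmatrix}0&M\\M^T&0\end{bmatrix},\qquad P:=\begin{bmatrix}X\otimes I&0\\0&0\end{bmatrix},\qquad J:=\begin{bmatrix}I\otimes B&0\\0&B\end{bmatrix}.
$$
The matrices $P$ and $J$ commute, and their norms are at most $\kappa$. With $\mathcal D(\tau):=e^{\tau P}(I+\tau J)^{-1}$ we obtain
$$
\varphi(\tau)=\tfrac1p\operatorname{tr}(\mathbf M\mathcal D(\tau))^p+\tau(d^TGh-\operatorname{tr}X)+\text{const}.
$$
Since $\mathbf M^p=\operatorname{diag}(MWM^T,Y^q)$, we have
$$
\operatorname{tr}(\mathbf M^pP)=\operatorname{tr}(\Gamma X),\quad\operatorname{tr}(\mathbf M^pJ)=g^Th,\quad\operatorname{tr}(\mathbf M^pP^2)=a,\quad\operatorname{tr}(\mathbf M^pJ^2)=b .
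$$

**First and second derivatives.** We have $\mathcal D'(0)=P-J$ and $\mathcal D''(0)=(P-J)^2+J^2$. Hence $\varphi'(0)=\langle v,\xi\rangle$, and
$$
\varphi''(0)=b+\mathcal Q(P-J),\qquad \mathcal Q(K):=\sum_{i=0}^{p-1}\operatorname{tr}(\mathbf M^iK\mathbf M^{p-i}K).
$$
Write a symmetric $K$ in an orthonormal eigenbasis of $\mathbf M$, with eigenvalues $\mu_\alpha$. Symmetrizing in the two indices gives
$$
\mathcal Q(K)=\frac12\sum_{\alpha,\beta}K_{\alpha\beta}^2(\mu_\alpha+\mu_\beta)^2\sum_{j=0}^{q-1}\mu_\alpha^{2j}\mu_\beta^{2(q-1-j)}\ge0 .
$$
The weighted arithmetic–geometric mean inequality, applied to $|\mu_\alpha|^i|\mu_\beta|^{p-i}$, gives $\mathcal Q(K)\le p\operatorname{tr}(\mathbf M^pK^2)$.

In $\mathcal Q(P)$ the terms with odd $i$ vanish, because odd powers of $\mathbf M$ have zero diagonal blocks. The terms with even $i$ are nonnegative. Thus $\mathcal Q(P)\ge a$. Since $\mathcal Q$ is a semidefinite quadratic form,
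$$
a\le2\mathcal Q(P-J)+2\mathcal Q(J)\le2p\,\varphi''(0),\qquad b\le\varphi''(0)\le b+2p(a+b).
$$
This proves (ii).

**Third derivative.** By the product rule, $\varphi'''(0)$ is a linear combination of traces
$$
\operatorname{tr}(\mathbf M^{i_1}K_1\mathbf M^{i_2}K_2\mathbf M^{i_3}K_3),\qquad i_1+i_2+i_3=p,\quad i_l\ge0,\quad K_l\in\{P,J\}. \tag{A.1}
$$
The absolute values of the coefficients sum to at most the third derivative of $p^{-1}(e^\tau/(1-\tau))^p$ at $0$. That derivative is $8p^2+6p+2\le12p^2$.

We claim that, for any symmetric $\mathbf M$, the trace (A.1) has modulus at most $\kappa\max_l\operatorname{tr}(\mathbf M^pK_l^2)$. By continuity we may assume that $\mathbf M$ is invertible. Write $\mathbf M=\Sigma|\mathbf M|$, where $\Sigma$ is the matrix sign of $\mathbf M$. In (A.1), replace $\mathbf M^{i_l}$ by $\Sigma^{i_l}|\mathbf M|^{pw_l}$, where the $w_l$ are complex and $w_1+w_2+w_3=1$.

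The resulting function is entire, and it is bounded when the real parts lie in the standard simplex. By the three-lines theorem, the supremum of its modulus over the imaginary parts is a log-convex function of the real parts. So it suffices to check the vertices of the simplex.

At the vertex $(1,0,0)$ the trace equals
$$
\operatorname{tr}\big(|\mathbf M|^qO_1K_1O_2K_2O_3K_3|\mathbf M|^q\big),
$$
where the $O_l$ are unitary and commute with $|\mathbf M|$. Its modulus is at most
$$
\big\||\mathbf M|^qK_1\big\|_F\;\|K_2\|\;\big\|K_3|\mathbf M|^q\big\|_F .
$$
The other vertices are handled by cyclic permutation. This proves the claim. Together with (ii), it gives
$$
|\varphi'''(0)|\le12p^2\kappa\max(a,b)\le24p^3\kappa\,\varphi''(0). \tag{A.2}
$$

**Other values of $\tau$.** At the state $z\oplus\tau\xi$, the same curve has direction $(e^{-\tau X/2}h,\,X)$, and $B$ is replaced by $(I+\tau B)^{-1}B$. Applying (ii) at that state shows that $\varphi''(\tau)\ge0$, which completes the proof of (i).

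If $\kappa\le1/(100p^3)$ and $0\le\tau\le1$, then (A.2) holds at $\tau$ with $\kappa/(1-\kappa)$ in place of $\kappa$. So $|\varphi'''|\le\frac{24}{99}\varphi''$ on $[0,1]$. Grönwall's inequality and $e^{24/99}<4/3$ give (iii). ∎
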